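\documentclass[a4paper]{amsart}

\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{hw}{Theorem (Hedenmalm and Wennman, \cite{HW})}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\ic}{\mathrm{i}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\qandq}{\quad \text{and} \quad}

\numberwithin{equation}{section}

\begin{document}

\title[Szeg\H{o}--Widom asymptotics with varying weights]{Szeg\H{o}--Widom Asymptotics of Polynomials Orthogonal with Varying Weights on the Line and in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the strong asymptotics of polynomials orthogonal with respect to \(e^{-2nQ}\mu\) when the support of the equilibrium measure has any finite number of components. The main result concerns area measures. It holds for every real-analytic field whose Laplacian does not vanish on the contact set, with no assumption on the shape of the support, which may be disconnected and may have cusps and double points. It also holds for \(C^2\) fields when the support has a smooth boundary, and for densities of Szeg\H{o} type. On the real line we treat any number of bands and every Szeg\H{o} measure, with no extra condition at the soft edges.
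\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper is about strong asymptotics of polynomials orthogonal with respect to the measures \(e^{-2nQ}\mu\), where \(n\) is the degree. Such polynomials are governed by the equilibrium measure in the field \(Q\). Its support is usually smaller than that of \(\mu\) and is not known in advance. On the real line this is the pushing effect familiar from multiple orthogonality \cite{ADY,DY}. In the plane, where the polynomials describe eigenvalues of random normal matrices, the support is called the droplet, and its boundary can be disconnected and singular. Our aim is a Szeg\H{o} theorem that does not depend on the shape of the support.

Let \(\Sigma\) be either a finite union of compact intervals in \(\R\) or the whole plane, and let \(Q\) be continuous on \(\Sigma\). If \(\Sigma=\C\), we allow \(Q\not\equiv+\infty\) to take the value \(+\infty\), and we require that
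\begin{equation}\label{growth}
\liminf_{z\to\infty} Q(z)/\log|z|>1 .
\end{equation}
The \emph{equilibrium measure} \(\sigma\) is the probability measure on \(\Sigma\) that minimizes \(\int(V^\sigma+2Q)d\sigma\), where \(V^\sigma(z):=-\int\log|z-x|d\sigma(x)\). Its support \(S\) is compact and \(V:=V^\sigma\) is continuous. There is a constant \(\ell\) such that
\begin{equation}\label{W}
W:=V+Q-\ell\geq0 \ \text{ on } \Sigma \qandq W=0 \ \text{ on } S,
\end{equation}
see \cite[Chapter~I]{ST}. The compact set \(\Lambda:=\{W=0\}\) is the \emph{contact set}. Given a component \(D\) of \(\overline\C\setminus S\), we put
\[
\Gamma:=\partial D, \qquad O:=\Lambda\cap D, \qquad \Phi(z):=\exp\left(\int\log(z-x)d\sigma(x)\right).
\]
The points of \(O\) are known as \emph{outposts}; typically there are none. The function \(\Phi\) is in general multivalued in \(D\), but \(|\Phi|=e^{-V}\) is single-valued. Continuation along a loop multiplies \(\Phi^{-n}\) by a unimodular number, which is determined by the \(\sigma\)-mass inside the loop. These numbers form a character \(\chi_n=\chi_1^n\) of the fundamental group of \(D\). We write \(T_n\) for the monic polynomial of degree \(n\) orthogonal with respect to \(e^{-2nQ}\mu\), and \(\PP_n\) for the space of polynomials of degree at most \(n\).

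On the line, Totik \cite[Theorem~14.4]{Totik} proved that \(T_n/\Phi^n\) converges to the normalized reciprocal of the Szeg\H{o} function of \(\mu\) when \(S=\Sigma\) is one interval. Denisov and Yattselev \cite[Theorem~4.3]{DY} allowed \(S\) to be a proper subinterval of \(\Sigma\), provided that \(\mu\) is uniformly Szeg\H{o} near its endpoints. For several intervals and \(Q=0\), Widom \cite{Widom} showed that \(T_n/\Phi^n\) follows the solution of an extremal problem that depends on \(\chi_n\). Varying weights with several bands were treated by Riemann--Hilbert methods in \cite{DKMVZ,MM}, for Lebesgue measure and analytic or sufficiently smooth \(Q\).

In the plane, let \(dA\) be the area measure, \(ds\) the one-dimensional Hausdorff measure, and \(q:=Q_{xx}+Q_{yy}\). The general result available is the following one (we quote only its leading term).

\begin{hw}
Let \(Q\in C^2(\C)\) be real-analytic with \(q>0\) near \(S\), and let \(d\mu=dA\). Assume that \(\Lambda=S\) and that \(\partial S\) is a smooth Jordan curve with exterior \(D\). Then
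\[
T_n(z)=(1+o(1))\,\Phi^n(z)\,G(\infty)/G(z)
\]
locally uniformly in \(D\). Here \(G\) is the outer function with \(|G|^2=q^{-1/2}ds/d\omega\) on \(\Gamma\), and \(\omega\) is the harmonic measure for \(\infty\).
\end{hw}

The proof in \cite{HW} continues \(\Phi\) analytically across \(\Gamma\) and foliates a neighborhood of \(\Gamma\) by images of the circle. It therefore needs an analytic field and a single smooth curve. The same is true of the kernel asymptotics in \cite{HW2,AC1}. As far as we know, other droplets have been handled only for special fields: rotation-invariant ones \cite{ACC}, fields with nested boundary curves that satisfy compatibility conditions \cite{AC2}, and explicit examples that reduce to Riemann--Hilbert problems, such as \cite{BBLM,BGM}. Local edge universality for general droplets was obtained in \cite{CW} without using orthogonal polynomials.

Our main result, Theorem~\ref{thm:plane}, removes these restrictions. Here is its simplest case. Note that \(q\geq0\) on \(\Lambda\) automatically, since \(W\) attains its minimum there.

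\begin{theorem}\label{thm:intro}
Let \(Q\) be real-analytic in \(\C\), satisfy \eqref{growth}, and have \(q>0\) on \(\Lambda\). Let \(d\mu=dA\) and let \(D\) be the unbounded component of \(\overline\C\setminus S\). Then
\[
T_n=\Phi^n\big(F_{\chi_n}+o(1)\big) \qandq \int|T_n|^2e^{-2nQ}dA=\sqrt{\frac\pi n}\,e^{-2n\ell}\big(\EE(\chi_n)+o(1)\big),
\]
the first formula holding locally uniformly in \(D\). Here \(F_\chi\) and \(\EE(\chi)\) are the minimizer and the minimum in the problem
\[
\EE(\chi)=\min\left\{\int_{\Gamma\cup O}|F|^2\frac{ds}{\sqrt q}:\ F\in H(\chi),\ F(\infty)=1\right\},
\]
where \(H(\chi)\) is the Hardy space of functions in \(D\) with character \(\chi\), see Section~\ref{sec:hardy}.
\end{theorem}

Thus, planar orthogonal polynomials behave like Widom's polynomials for the measure \(q^{-1/2}ds\) on the free boundary. Their normalized norms are asymptotically quasi-periodic in \(n\), and cusps and double points cause no correction at leading order. Theorem~\ref{thm:plane} also covers fields that are only \(C^2\), measures \(v\,dA\) that satisfy a planar version of the uniform Szeg\H{o} condition of \cite{DY}, and the reproducing kernel in every component of \(\overline\C\setminus S\). In Theorem~\ref{thm:line} we prove the corresponding statement on the line, for any number of bands and every Szeg\H{o} measure.

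Both theorems follow from one criterion, Theorem~\ref{thm:criterion}, which reduces the problem to a lower and an upper bound for norms. This is the usual scheme of \(\Gamma\)-convergence, applied to Widom's extremal problem. In the plane the lower bound comes from a sharp trace inequality (Lemma~\ref{lem:trace}), and the upper bound from an explicit extension into the droplet (Lemma~\ref{lem:extension}). Neither uses analytic continuation. The extension is turned into a polynomial by H\"ormander's estimate, as in \cite{AHM,HW}.

Some features of earlier work are not recovered here. We obtain no rates and no pointwise asymptotics on \(\Gamma\), whereas \cite{HW} gives a complete expansion in its setting. Also, our field does not depend on \(n\), whereas \cite{Totik,DY} allow it to.

\section{Hardy Spaces of Multiplicative Functions}
\label{sec:hardy}

In this section \(D\) is a finitely connected component of \(\overline\C\setminus S\) whose boundary has no one-point components. Fix a conformal map \(\varphi:\Omega\to D\), where \(\Omega\) is a bounded domain whose boundary consists of \(p\) disjoint circles. Boundary values of functions in \(D\) are understood as non-tangential limits on \(\partial\Omega\). Fix \(o\in D\), with \(o=\infty\) if \(D\) is unbounded, and regard the harmonic measure \(\omega\) for \(o\) as a measure on \(\partial\Omega\).

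A \emph{multiplicative function} with character \(\chi\) is a holomorphic function on the universal cover of \(D\) that is multiplied by the unimodular number \(\chi(\gamma)\) under each deck transformation \(\gamma\). Its modulus is a function on \(D\). The characters form a torus of dimension \(p-1\). Locally uniform convergence refers to the cover, on which we fix a point over \(o\). If \(o=\infty\), we normalize \(\Phi(z)/z\to1\) at that point. For \(P\in\PP_n\), the quotient \(P/\Phi^n\) is a bounded multiplicative function with character \(\chi_n\).

If \(\log\varrho\in L^1(\omega)\), let \(G(\varrho)\) be the multiplicative function, positive at \(o\), for which \(\log|G(\varrho)|^2\) is the Poisson integral of \(\log\varrho\). Let \(\nu\) be a finite measure on \(D\cup\partial\Omega\) whose boundary part is \(\varrho\,\omega\), with \(\log\varrho\in L^1(\omega)\). Following \cite{Widom}, denote by \(H(\chi)\) the space of multiplicative functions \(F\) with character \(\chi\) such that \(|FG(\varrho)|^2\) has a harmonic majorant and
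\[
\|F\|^2:=\int|F|^2d\nu<\infty .
\]
The value at \(o\) of the least harmonic majorant is \(\int|F|^2\varrho\,d\omega\). Hence, \(H(\chi)\) is a Hilbert space with a reproducing kernel \(k_\chi(z,w)\). The function \(F_\chi:=k_\chi(\cdot,o)/k_\chi(o,o)\) has the least norm among those with \(F(o)=1\), and we put \(\EE(\chi):=\|F_\chi\|^2=1/k_\chi(o,o)\). If \(p=1\) and \(\nu(D)=0\), then \(F_\chi=G(\varrho)(o)/G(\varrho)\), as in Szeg\H{o}'s theorem.

Let \(\|\cdot\|_n\) be Hilbert norms on \(\PP_n\). Denote by \(K_n\) their reproducing kernels and by \(T_n\) the monic polynomials of degree \(n\) with the least norm. We assume the following along every sequence of indices for which \(\chi_n\) converges to a character \(\chi\):
\emph{
\begin{itemize}
\item[$(L)$] if \(P_n\in\PP_n\) and \(\|P_n\|_n\) is bounded, then \(P_n/\Phi^n\) has a locally uniformly convergent subsequence, and along any such subsequence the limit \(F\) lies in \(H(\chi)\) and satisfies \(\|F\|\leq\liminf\|P_n\|_n\);
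\item[$(U)$] for every \(F\in H(\chi)\) and \(\epsilon>0\) there are \(\widetilde F\in H(\chi)\) and \(P_n\in\PP_n\) such that \(\|F-\widetilde F\|<\epsilon\), \(P_n/\Phi^n\to\widetilde F\) locally uniformly, and \(\limsup\|P_n\|_n\leq\|F\|+\epsilon\).
\end{itemize}}

\begin{theorem}\label{thm:criterion}
The function \(\EE\) is positive and continuous. Under conditions \((L)\) and \((U)\),
\begin{equation}\label{kernel}
K_n(z,w)=\Phi^n(z)\overline{\Phi^n(w)}\big(k_{\chi_n}(z,w)+o(1)\big)
\end{equation}
locally uniformly in \(D\times D\). If \(D\) is unbounded, then, locally uniformly in \(D\),
\begin{equation}\label{monic}
T_n(z)=\Phi^n(z)\big(F_{\chi_n}(z)+o(1)\big) \qandq \|T_n\|_n^2=\EE(\chi_n)+o(1).
\end{equation}
\end{theorem}

We start with a standard device for changing characters. For \(t\in\R^{p-1}\), let \(M_t\) be the zero-free multiplicative function, positive at \(o\), for which \(\log|M_t|\) equals \(t_j\) on the \(j\)-th circle and \(0\) on the last one. It is holomorphic across \(\partial\Omega\). The period matrix of the harmonic measures of \(p-1\) circles is non-degenerate. Therefore, every character is the character of some \(M_t\). Moreover, if a sequence of characters tends to the trivial one, the corresponding vectors \(t\) can be chosen to tend to \(0\), and then \(M_t\to1\) together with its derivative up to \(\partial\Omega\).

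\begin{lemma}\label{lem:lsc}
Let \(\varrho_n\in L^1(\omega)\) and \(\log\varrho_n\to\log\varrho\) in \(L^1(\omega)\). Let \(F_n\) be multiplicative functions whose characters tend to \(\chi\). Assume that each \(|F_nG(\varrho_n)|^2\) has a harmonic majorant (which is so if \(F_n\) is bounded) and that \(\int|F_n|^2\varrho_nd\omega\) is bounded. Then \(F_n\) has a locally uniformly convergent subsequence. Along any such subsequence the limit \(F\) has character \(\chi\), \(|FG(\varrho)|^2\) has a harmonic majorant, and
\[
\int|F|^2\varrho\,d\omega\leq\liminf\int|F_n|^2\varrho_nd\omega .
\]
\end{lemma}
\begin{proof}
The least harmonic majorants of \(|F_nG(\varrho_n)|^2\) are bounded at \(o\). By Harnack's inequality they form a normal family, and their limits majorize the limits of \(|F_nG(\varrho_n)|^2\). It remains to note that \(G(\varrho_n)\to G(\varrho)\) locally uniformly.
\end{proof}

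\begin{lemma}\label{lem:density}
Let \(\lambda\) be a finite singular measure on \(\partial\Omega\), let \(Y\subset\partial\Omega\) be finite, and let \(m\geq0\) be an integer. For every \(F\in H(\chi)\) there are \(\widetilde F\in H(\chi)\) that are holomorphic across \(\partial\Omega\), vanish to order \(m\) on \(Y\), and make \(\|F-\widetilde F\|^2+\int|\widetilde F|^2d\lambda\) arbitrarily small.
\end{lemma}
\begin{proof}
Suppose that \(u_k\geq0\) and \(\int u_kd\omega\to0\). Then \(G(e^{-2u_k})\to1\) locally uniformly, so there are \(t_k\to0\) for which \(B_k:=G(e^{-2u_k})M_{t_k}\) is single-valued. Since \(|B_k|\leq1+o(1)\) and \(B_k(o)\to1\), we have \(B_k\to1\) locally uniformly and in \(L^2(\omega)\). By dominated convergence, \(B_kF\to F\) in \(H(\chi)\). We now modify \(F\) four times.

First, take \(u_k=\log^+(|F|/k)\). As \(F\) is of the Smirnov class, \(B_kF\) is bounded. So we may assume that \(F\) is bounded.

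Second, divide \(F\) by a function \(M_t\) with the same character. By the Cauchy formula, the quotient is a sum of \(p\) functions, each bounded and holomorphic on one side of a single circle. Their dilations converge boundedly, both in \(\Omega\) and almost everywhere on \(\partial\Omega\). So we may assume that \(F\) is holomorphic across \(\partial\Omega\).

Third, since \(\lambda\) is singular, there are real-analytic \(u_k\geq0\) with \(\int u_kd\omega\to0\) and \(\int e^{-2u_k}d\lambda\to0\). The corresponding \(B_kF\) are holomorphic across \(\partial\Omega\), and \(\int|B_kF|^2d\lambda\to0\).

Finally, for each \(a\in Y\) multiply by \(((\zeta-a)/(\zeta-a_k))^m\), where \(a_k\to a\) along the outer normal. This factor is bounded by \(2^m\) and tends to \(1\) on \(\overline\Omega\setminus\{a\}\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
It suffices to argue along sequences for which \(\chi_n\to\chi\). The function \(k_n(z,w):=K_n(z,w)/(\Phi(z)\overline{\Phi(w)})^n\) is the reproducing kernel of the space of quotients \(P/\Phi^n\) with the norm \(\|P\|_n\). By \((L)\), point evaluations on these spaces are bounded uniformly in \(n\) and locally uniformly in the point. Hence, the kernels \(k_n\) form a normal family, and the norms of \(k_n(\cdot,w)\) are bounded.

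The function \(k_n(\cdot,w)\) minimizes \(\|P\|_n^2-2\re(P/\Phi^n)(w)\). Let \(F\) be any of its limits. Conditions \((L)\) and \((U)\) give
\[
\|F\|^2-2\re F(w)\leq\|F_1\|^2-2\re F_1(w) \quad\text{for all}\quad F_1\in H(\chi).
\]
Therefore \(F=k_\chi(\cdot,w)\), and so \(k_n\to k_\chi\).

The same argument applies to the spaces \(H(\chi')\) as \(\chi'\to\chi\). For them, \((L)\) follows from Lemma~\ref{lem:lsc} and Fatou's lemma, and \((U)\) follows by multiplication by \(M_t\). Thus, \(k_\chi\) depends continuously on \(\chi\), which proves \eqref{kernel}. Also, \(k_\chi(o,o)>0\) because \(H(\chi)\) contains some \(M_t\). If \(o=\infty\), then \((P/\Phi^n)(o)\) is the coefficient of \(z^n\) in \(P\). Hence, \(k_n(\cdot,o)=T_n/(\Phi^n\|T_n\|_n^2)\), and \eqref{monic} follows.
\end{proof}

\section{OPs with Varying Weights on Several Intervals}

In this section \(\Sigma\subset\R\), and \(d\mu=\mu'dx+d\mu^s\) is a finite measure on \(\Sigma\) with singular part \(\mu^s\). We write \(f\lesssim g\) if \(f\leq Cg\) for some constant \(C\). Assume that
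\emph{
\begin{itemize}
\item[$(a)$] \(S\) is a union of disjoint non-degenerate intervals \(\Delta_1,\ldots,\Delta_p\), and \(\sigma\) has a density that is continuous inside them and satisfies \(d(x)^{\varkappa_1}\lesssim\sigma'(x)\lesssim d(x)^{\varkappa_2}\) for some \(\varkappa_1\geq\varkappa_2>-1\), where \(d(x)\) is the distance to the nearest endpoint;
\item[$(b)$] \(\log\mu'\) is integrable with respect to the arcsine distribution of each \(\Delta_j\).
\end{itemize}}
Nothing is required of \(\mu\) or \(W\) on \(\Sigma\setminus S\). Let \(D=\overline\C\setminus S\) and let \(F_\pm\) denote the boundary values from the two half-planes. Define
\[
\|F\|^2:=\int_S\big(|F_+|^2+|F_-|^2\big)\mu'dx+\int_O|F|^2d\mu
\]
and
\[
\|P\|_n^2:=e^{2n\ell}\int|P|^2e^{-2nQ}d\mu=\int|P|^2e^{2n(V-W)}d\mu .
\]
By \((b)\), the first norm is of the kind considered in Section~\ref{sec:hardy}.

\begin{theorem}\label{thm:line}
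Under conditions \((a)\) and \((b)\), formulae \eqref{kernel} and \eqref{monic} hold.
\end{theorem}

For \(p=1\) and \(O=\varnothing\), formula \eqref{monic} is the one in \cite[Theorem~4.3]{DY}. So the uniform Szeg\H{o} condition is not needed there if the field is fixed. We verify \((L)\) and \((U)\) in three lemmas, assuming that \(\chi_n\to\chi\).

\begin{lemma}
Condition \((L)\) holds.
\end{lemma}
\begin{proof}
Put \(F_n=P_n/\Phi^n\) and \(y_n=P_ne^{nV}\). Since \(|F_{n\pm}|=|y_n|\) on \(S\), Lemma~\ref{lem:lsc} gives a convergent subsequence. Let \(F\) be its limit. After division by suitable \(M_{t_n}\to1\), the functions \(F_n\) form a bounded and pointwise convergent sequence in the Hilbert space defined by the boundary part of the norm. Hence, \(F_{n\pm}\to F_\pm\) weakly in \(L^2:=L^2(S,\mu'dx)\).

With the principal branches of \(\Phi\) in the half-planes, we have \(y_n=F_{n+}u_n=F_{n-}\overline u_n\), where \(u_n(x)=\exp(\pi\ic n\sigma([x,\infty)))\). As \(\sigma'>0\) inside the bands, a change of variable and the Riemann--Lebesgue lemma show that \(u_n^2\to0\) weak\(^*\) in \(L^\infty(S)\). Therefore,
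\[
0\leq\|y_n-F_+u_n-F_-\overline u_n\|_{L^2}^2=\|y_n\|_{L^2}^2-\|F_+\|_{L^2}^2-\|F_-\|_{L^2}^2+o(1).
\]
The integral over \(O\) is handled by Fatou's lemma.
\end{proof}

\begin{lemma}\label{lem:oneband}
Let \(\sigma_0\) be a probability measure on an interval \(\Delta\) whose density is as in \((a)\), and let \(\Phi_0(z)=\exp\int\log(z-x)d\sigma_0(x)\). Let \(g\) be holomorphic in \(\overline\C\setminus\Delta\) and continuous up to each side of \(\Delta\). Then there are \(R_m\in\PP_m\) such that \(R_m/\Phi_0^m\to g\) locally uniformly off \(\Delta\), \(|R_m/\Phi_0^m|\leq|g_+|+|g_-|+o(1)\) uniformly on \(\Delta\), and
\[
\limsup\int_\Delta|R_m/\Phi_0^m|^2f\,dx\leq\int_\Delta\big(|g_+|^2+|g_-|^2\big)f\,dx \quad\text{for all}\quad 0\leq f\in L^1(\Delta).
\]
\end{lemma}
\begin{proof}
We may take \(\Delta=[-1,1]\) and write \(z=(\zeta+\zeta^{-1})/2\), \(|\zeta|\leq1\). We use \cite[Theorem~10.2]{Totik} in the form recorded in \cite[Section~3]{DY}. It provides polynomials \(H_m\) of degree \(m-i_m\), \(i_m\to\infty\), such that \(\iota_m:=|H_m/\Phi_0^m|^2\) satisfies \(0<\iota_m\leq1\) on \(\Delta\), and the integral of \(\log\iota_m\) against the arcsine distribution tends to \(0\).

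By the Fej\'er--Riesz theorem, \(|H_m(z)|=|h_m(\zeta)|\) for \(|\zeta|=1\), where \(h_m\) is a real polynomial of degree at most \(2(m-i_m)\) with \(h_m(0)>0\) and no zeros in the closed disk. Choose polynomials \(g_m(\zeta)\) of degree at most \(i_m\) that converge to \(g\) uniformly in the disk. The symmetric Laurent polynomial
\[
R_m:=\zeta^{-m}h_m(\zeta)g_m(\zeta)+\zeta^mh_m(1/\zeta)g_m(1/\zeta)
\]
is a polynomial in \(z\) of degree at most \(m\), and
\[
\frac{R_m}{\Phi_0^m}=\frac{h_m(\zeta)}{(\zeta\Phi_0)^m}\Big(g_m(\zeta)+B_m(\zeta)g_m(1/\zeta)\Big), \qquad B_m(\zeta):=\zeta^{2m}\frac{h_m(1/\zeta)}{h_m(\zeta)} .
\]
The first factor is an outer function with boundary modulus \(\sqrt{\iota_m}\leq1\), so it tends to \(1\) locally uniformly. Further, \(B_m\) is a Blaschke product divisible by \(\zeta^{2i_m}\). Hence, \(B_m(\zeta)g_m(1/\zeta)\to0\) locally uniformly in the disk, and \(B_m\to0\) weak\(^*\) in \(L^\infty\) of the circle. All three claims follow.
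\end{proof}

\begin{lemma}
Condition \((U)\) holds.
\end{lemma}
\begin{proof}
We build \(P_n\) as a product with one factor for each band, by analogy with Angelesco polynomials. By Lemma~\ref{lem:density}, it is enough to take \(F\in H(\chi)\) holomorphic across \(\partial\Omega\) and to find \(P_n\in\PP_n\) with \(P_n/\Phi^n\to F\) and
\begin{equation}\label{lineupper}
\limsup\|P_n\|_n^2\leq\|F\|^2+2\int_S\big(|F_+|^2+|F_-|^2\big)d\mu^s .
\end{equation}
After adding a small multiple of some \(M_t\), we may assume that \(F\) has no zeros on the boundary or at infinity. Let \(r\) be the monic polynomial with the same zeros as \(F\). Choose \(t_n\to0\) so that \(F_n:=FM_{t_n}\) has character \(\chi_n\). Then \(F_n\Phi^n\) is single-valued.

Put \(\sigma_j=\sigma(\Delta_j)\) and let \(\Phi_j\) correspond to the measure \(\sigma|_{\Delta_j}/\sigma_j\), so that \(\Phi=\prod\Phi_j^{\sigma_j}\). Let \(n_j\) be the winding number of \(F_n\Phi^n/r\) around \(\Delta_j\). Then \(\sum n_j=n-\deg r\). Moreover, \(n_j-n\sigma_j\) converges, since it is the increment of \(\arg F_n/2\pi\) around \(\Delta_j\). Consequently,
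\begin{equation}\label{factor}
F_n=re^{L_n}\prod_j\Phi_j^{n_j-n\sigma_j},
\end{equation}
where the functions \(L_n\) are single-valued in \(D\), are continuous up to each side of \(S\), and converge uniformly to some \(L\). By the Cauchy formula, \(L=\sum L^{(j)}\) with \(L^{(j)}\) holomorphic off \(\Delta_j\).

Let \(R^{(j)}_m\) be the polynomials from Lemma~\ref{lem:oneband} for \(\Phi_j\) and \(g=e^{L^{(j)}}\). Put \(P_n:=r\prod R^{(j)}_{n_j}\). Then
\[
\frac{P_n}{\Phi^n}=F_ne^{-L_n}\prod_j\frac{R^{(j)}_{n_j}}{\Phi_j^{n_j}}\to F
\]
locally uniformly in \(D\). Uniformly on \(\Delta_j\), the modulus of the left-hand side is \((1+o(1))\,b_j\,|R^{(j)}_{n_j}/\Phi_j^{n_j}|\), where \(b_j:=|Fe^{-L^{(j)}}|\). By \eqref{factor}, \(b_j\) has the same values on the two sides of \(\Delta_j\). Hence, Lemma~\ref{lem:oneband} bounds the contribution of \(S\) as claimed in \eqref{lineupper}. It also shows that \(P_n/\Phi^n\) is uniformly bounded on \(S\), and therefore in \(D\). By dominated convergence, the contribution of \(\Sigma\setminus S\) tends to \(\int_O|F|^2d\mu\).
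\end{proof}

\section{OPs with Varying Weights in the Plane}

In this section \(\Sigma=\C\), \(d\mu=v\,dA\), and \(D\) is any component of \(\overline\C\setminus S\). We call \(z_0\in\Gamma\) \emph{regular} if, near \(z_0\), the set \(\Lambda\) is the closed region on one side of a \(C^{1,\alpha}\) arc for some \(\alpha>0\). Let \(Z\) be the set of the remaining points of \(\Gamma\). Assume that
\emph{
\begin{itemize}
\item[$(A)$] \(Q\) is of class \(C^2\) and \(q>0\) in a neighborhood of \(\Lambda\cap\overline D\);
\item[$(B)$] \(Q\) is real-analytic in a neighborhood of \(Z\).
\end{itemize}}
Condition \((B)\) holds trivially if \(\Gamma\) is regular or if \(Q\) is real-analytic. The next proposition collects the geometric consequences of \((A)\) and \((B)\).

\begin{proposition}\label{prop:geometry}
The domain \(D\) is finitely connected, \(Z\) is finite, and \(O\) is a compact subset of finitely many \(C^1\) arcs in \(D\). Let \(z_0\in\Gamma\), \(q_0=q(z_0)\), and \(\epsilon\in(0,1/2)\). In suitable Cartesian coordinates centered at \(z_0\), the following holds in every sufficiently small square \(\{|x|,|y|<\delta\}\). We have \(\Lambda=S\) and \(|q-q_0|\leq\epsilon q_0\), and
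\begin{itemize}
\item[(i)] if \(z_0\) is regular, then \(S=\{y\leq\gamma(x)\}\), where \(|\gamma'|\leq\epsilon\), and
\[
2W\geq(1-\epsilon)q_0(y-\gamma(x))^2 \quad\text{for}\quad y>\gamma(x);
\]
\item[(ii)] if \(z_0\in Z\), then \(S=\{x\in J,\ \gamma_-(x)\leq y\leq\gamma_+(x)\}\), where \(J=(-\delta,\delta)\) (a double point) or \(J=[0,\delta)\) (a cusp). Here \(\gamma_\pm\in C^1(J)\), \(\gamma_\pm(0)=0\), \(|\gamma_\pm'|\leq\epsilon\), and \(\gamma_+-\gamma_-\gtrsim|x|^k\) for some integer \(k\). Moreover, \(W_{yy}\geq q_0/2\) off \(S\).
\end{itemize}
The map \(\varphi\) is \(C^1\) up to \(\partial\Omega\), and it is one-to-one there outside a finite set. Its derivative vanishes on \(\partial\Omega\) only at the preimages of cusps, where \(\varphi\) is holomorphic and \(\varphi'\) has simple zeros.
\end{proposition}

Since \(\Gamma\) has zero area, a Szeg\H{o} condition must tie the values of \(v\) on \(\Gamma\) to those nearby. Let \(\Gamma_t:=\{z:\dist(z,\Gamma)<t\}\). Borrowing the term from \cite{DY}, we call \(v\) \emph{uniformly Szeg\H{o}} on \(\Gamma\) if for every \(\epsilon>0\) there is a continuous function \(h\) on \(\C\) such that
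\begin{equation}\label{usz}
\int_\Gamma|\log v-h|\,ds+\limsup_{t\downarrow0}\frac1t\int_{\Gamma_t}|\log v-h|\,dA<\epsilon .
\end{equation}
Positive continuous functions have this property. So do their products with \(|z-a|^c\), \(c>0\), and with \(\exp(-|z-a|^{-c})\), \(0<c<1\), where \(a\in\Gamma\). We assume that
\emph{
\begin{itemize}
\item[$(C)$] \(v\) is a Borel function with \(0\leq v(z)\lesssim(1+|z|)^N\) for some \(N\), it is uniformly Szeg\H{o} on \(\Gamma\), and it is continuous and positive near \(Z\cup O\).
\end{itemize}}
Define
\[
\|F\|^2:=\int_{\Gamma\cup O}|F|^2\frac{v\,ds}{\sqrt q}
\]
and
\[
\|P\|_n^2:=\sqrt{\frac n\pi}\,e^{2n\ell}\int|P|^2e^{-2nQ}v\,dA=\sqrt{\frac n\pi}\int|P|^2e^{2n(V-W)}v\,dA .
\]
The second norm is finite on \(\PP_n\) for large \(n\) by \eqref{growth}. The first is of the kind considered in Section~\ref{sec:hardy}, with \(\varrho\) comparable to \(v|\varphi'|\). Indeed, \(\omega\lesssim ds\) away from \(Z\), and hence \(\log\varrho\in L^1(\omega)\).

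\begin{theorem}\label{thm:plane}
Under conditions \((A)\)--\((C)\), formula \eqref{kernel} holds. If \(D\) is unbounded, then \eqref{monic} holds as well.
\end{theorem}

Theorem~\ref{thm:intro} is the case of real-analytic \(Q\) and \(v=1\). As a check on the constants, take \(Q=|z|^2/2\). Then \(S\) is the unit disk, \(q=2\), \(\ell=1/2\), \(T_n=z^n\), and \(\EE=\sqrt2\pi\). The norm formula reads \(\pi\, n!/n^{n+1}\sim\pi\sqrt{2\pi/n}\,e^{-n}\), which is Stirling's formula.

\subsection{Proof of Proposition~\ref{prop:geometry}}

The function \(\ell-V\) solves the obstacle problem with obstacle \(Q\). Hence, near \(\Lambda\cap\overline D\), the gradient of \(W\) is Lipschitz and vanishes on \(\Lambda\), and \(2\pi\,d\sigma=q1_\Lambda dA\), see \cite{Caffarelli,HM}. In particular, the interior of \(\Lambda\) lies in \(S\) there, and \(\Lambda\) has positive area in every neighborhood of a point of \(\Gamma\).

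Let \(z_0\) be regular, and choose coordinates with \(\gamma'(0)=0\). Take points \(x_j+\ic(\gamma(x_j)+d_j)\to0\) with \(d_j>0\). The functions
\[
\zeta\mapsto d_j^{-2}\,W\big(x_j+\ic\gamma(x_j)+d_j\zeta\big)
\]
are locally bounded in \(C^{1,1}\). Each of their limits vanishes in the lower half-plane and has Laplacian \(q_0\) in the upper one. It differs from \(q_0(\max\{\mathrm{Im}\,\zeta,0\})^2/2\) by a harmonic function that vanishes in a half-plane, so the two coincide. Evaluating at \(\zeta=\ic\) proves (i).

Let \(z_0\in Z\) and write \(Q(z)=\mathcal Q(z,\bar z)\) with \(\mathcal Q\) holomorphic. Since \(q_0\neq0\), the equation
\begin{equation}\label{schwarz}
\partial_1\mathcal Q(z,\mathcal S(z))=-\partial V(z)
\end{equation}
defines a continuous function \(\mathcal S\) near \(z_0\) with \(\mathcal S(z_0)=\bar z_0\). It is holomorphic off \(\Lambda\) and equals \(\bar z\) on \(\Lambda\). That is, \(\mathcal S\) is a Schwarz function, cf.\ \cite{HM}. Sakai's theorem \cite[Theorem~5.2]{Sakai} then leaves four possibilities for \(\Lambda\) near \(z_0\):
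\begin{itemize}
\item it lies on an analytic arc;
\item it is one side of an analytic arc;
\item it is the region between two distinct tangent analytic arcs;
\item its complement is \(T(H)\), where \(H\) is a small upper half-disk, \(T\) is holomorphic at \(0\) and univalent on \(\overline H\), and \(T-z_0\) has a double zero at \(0\).
\end{itemize}
The first is excluded by positivity of area and the second by \(z_0\in Z\). In the last case the boundary is \(x=s^2\), \(y=\eta(s)\), where \(\eta\) is analytic, \(\eta(s)=O(s^3)\), and \(\eta(s)\neq\eta(-s)\) for \(s\neq0\). This gives the description of \(S\) in (ii).

At a double point, \(\mathcal S\) continues analytically from each side. At a cusp, \(\mathcal S(T(\zeta))=\overline{T(\bar\zeta)}\), and so \(\mathcal S'(T(\zeta))=\overline{T'(\bar\zeta)}/T'(\zeta)\) is holomorphic at \(0\). By \eqref{schwarz}, in both cases the Hessian of \(W\) is continuous up to the boundary from each side. On the boundary it annihilates the tangent vector and has trace \(q\). Hence, \(W_{yy}\to q_0\) at \(z_0\), which completes the proof of (ii).

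It follows that \(Z\) is finite, that \(\Gamma\) has finitely many components, and that \(O\) is compact. Near a point of \(O\), the function \(W\) is \(C^2\) with positive Laplacian, so \(W_{yy}>0\) in suitable coordinates. There \(O\) lies on the \(C^1\) graph \(\{W_y=0\}\). Finally, the claims about \(\varphi\) follow from the Kellogg--Warschawski theorem \cite[Section~3.3]{Pommerenke} away from cusps, and from the reflection principle for \(T^{-1}\circ\varphi\) at cusps. \qed

\subsection{The Lower Bound}

From now on \(\chi_n\to\chi\). We first compute the contribution of the outposts.

\begin{lemma}\label{lem:outposts}
If \(f\) is continuous with compact support in \(D\cap\C\), then
\[
\sqrt{\frac n\pi}\int fe^{-2nW}dA\to\int_O f\,\frac{ds}{\sqrt q}.
\]
\end{lemma}
\begin{proof}
We may assume that \(f\) is supported in a small square centered on \(O\), in which \(W_{yy}>0\) and \(\{W_y=0\}\) is a graph \(y=\gamma(x)\). By Laplace's method, \(\sqrt{n/\pi}\int fe^{-2nW}dy\) is bounded, tends to \(fW_{yy}^{-1/2}\) if \((x,\gamma(x))\in O\), and tends to \(0\) otherwise. Since \(\nabla W=0\) on \(O\), at non-isolated points of \(O\) the Hessian of \(W\) annihilates \((1,\gamma')\). Hence, \(q=(1+\gamma'^2)W_{yy}\) at these points, and \(W_{yy}^{-1/2}dx=q^{-1/2}ds\).
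\end{proof}

Fix \(R,r>0\). Let \(\theta\) be equal to \(1/2\) within distance \(r\) of \(Z\) and to \(1\) elsewhere, and put \(c_R:=1-e^{-R^2}\). For \(a\in\Gamma\), consider the probability measure
\[
dJ_a(z):=\frac{nq(a)}{\pi c_R}\,e^{-nq(a)|z-a|^2}dA(z) \quad\text{on the disk}\quad nq(a)|z-a|^2\leq R^2,
\]
and define \(v_n(a):=\exp\int\log v\,dJ_a\). All these disks lie in \(\Gamma^n:=\Gamma_{C/\sqrt n}\), where \(C\) depends on \(R\).

\begin{lemma}\label{lem:trace}
We have \(\log v_n\to\log v\) in \(L^1(\omega)\). Moreover, uniformly over all polynomials \(P\),
\[
\int_\Gamma|P|^2e^{-2nQ}\,\frac{\theta v_n\,ds}{\sqrt q}\leq\big(c_R^{-1}+o(1)\big)\sqrt{\frac n\pi}\int_{\Gamma^n}|P|^2e^{-2nQ}v\,dA .
\]
\end{lemma}
\begin{proof}
The part of \(\Gamma\) in a disk of radius \(C/\sqrt n\) has length \(O(n^{-1/2})\). Therefore, for continuous \(h\),
\[
\int_\Gamma\int|\log v-h|\,dJ_a\,ds(a)\lesssim\sqrt n\int_{\Gamma^n}|\log v-h|\,dA .
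\]
As \(\int h\,dJ_a\to h(a)\) uniformly, \eqref{usz} gives \(\log v_n\to\log v\) in \(L^1(ds)\). The convergence is uniform near \(Z\), and \(\omega\lesssim ds\) elsewhere. This proves the first claim.

Put \(\Psi=|P|^2e^{-2nQ}\). For \(a\in\Gamma\setminus Z\), let \(\xi\) and \(\eta\) be the tangential and normal components of \(z-a\). Since \(J_a\) is rotation-invariant, Taylor's formula gives
\[
2n\int\big(Q-Q(a)\big)dJ_a=nq(a)\int\eta^2dJ_a+o(1)
\]
uniformly in \(a\). Hence, by the subharmonicity of \(\log|P|\),
\[
\log\Psi(a)\leq\int\log\big(\Psi e^{nq(a)\eta^2}\big)dJ_a+o(1).
\]
Add \(\log v_n(a)\) to both sides and apply Jensen's inequality. The Gaussian factor in \(\eta\) cancels, and we obtain
\begin{equation}\label{pointwise}
\Psi(a)v_n(a)\leq\big(c_R^{-1}+o(1)\big)\frac{nq(a)}\pi\int_{\mathrm{supp}\,J_a}\Psi v\,e^{-nq(a)\xi^2}dA .
\end{equation}
Now integrate \eqref{pointwise} against \(\theta q^{-1/2}ds\) and use Fubini's theorem. It remains to check that, uniformly in \(z\),
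\begin{equation}\label{bracket}
\int_{\{a\in\Gamma:\ z\in\mathrm{supp}\,J_a\}}\theta(a)\sqrt{\frac{nq(a)}\pi}\,e^{-nq(a)\xi^2}ds(a)\leq1+o(1).
\end{equation}
All points \(a\) involved are within \(O(n^{-1/2})\) of \(z\). Along a single \(C^1\) arc, \(q(a)\) is therefore constant up to \(o(1)\), and \(\xi=s_0-s+o(n^{-1/2})\), where \(s\) is arclength and \(s_0\) is a constant. So one arc contributes at most \((1+o(1))\sup\theta\). Let \(n\) be large. If \(\dist(z,Z)\geq r/2\), only one arc is involved. Otherwise there are at most two, and \(\theta=1/2\) on them. This proves \eqref{bracket}.
\end{proof}

\begin{lemma}
Condition \((L)\) holds.
\end{lemma}
\begin{proof}
Put \(F_n=P_n/\Phi^n\). Let \(0\leq f\leq1\) be a continuous function that equals \(1\) on \(O\) and is supported in a small neighborhood of \(O\), away from \(\Gamma\). Since \(W=0\) on \(\Gamma\), Lemma~\ref{lem:trace} gives
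\[
\|P_n\|_n^2\geq\big(c_R-o(1)\big)\int_\Gamma|F_n|^2\frac{\theta v_n\,ds}{\sqrt q}+\sqrt{\frac n\pi}\int f|F_n|^2e^{-2nW}v\,dA .
\]
By Lemma~\ref{lem:lsc}, the sequence \(F_n\) has a convergent subsequence. Since \(1/2\leq\theta\leq1\), its limit \(F\) belongs to \(H(\chi)\). Along this subsequence, Lemmas~\ref{lem:lsc} and~\ref{lem:outposts} yield
\[
\liminf\|P_n\|_n^2\geq c_R\int_\Gamma|F|^2\frac{\theta v\,ds}{\sqrt q}+\int_O|F|^2\frac{v\,ds}{\sqrt q}.
\]
It remains to let \(R\to\infty\) and \(r\to0\).
\end{proof}

\subsection{The Upper Bound}

Let \(k\geq1\) be an exponent that serves in Proposition~\ref{prop:geometry}(ii) for all points of \(Z\). By Lemma~\ref{lem:density}, it is enough to consider \(F\in H(\chi)\) that are holomorphic across \(\partial\Omega\) and vanish to order \(2k\) on \(\varphi^{-1}(Z)\). Choose \(t_n\to0\) so that \(F_n:=FM_{t_n}\) has character \(\chi_n\). By Proposition~\ref{prop:geometry}, the derivatives \(dF_n/dz\) are uniformly bounded near \(\Gamma\), and \(|F_n(z)|\lesssim\dist(z,Z)^k\) near \(Z\).

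Below, \(C\) may depend on \(F\) but not on \(\epsilon\) or \(n\), while \(C_\epsilon\) may also depend on \(\epsilon\). We apply \(\|\cdot\|_n\) to arbitrary functions by means of the same integral.

\begin{lemma}\label{lem:extension}
For each \(\epsilon\in(0,1/2)\) there are locally Lipschitz functions \(u_n\) on \(\C\) that equal \(F_n\Phi^n\) in \(D\) and vanish outside \(D\cup S\), and such that
\begin{equation}\label{ext}
\limsup\|u_n\|_n^2\leq\|F\|^2+C\epsilon \qandq \limsup\frac1{\sqrt n}\int|\dbar u_n|^2e^{2nV}dA\leq C\epsilon^2 .
\end{equation}
Moreover, \(\dbar u_n\) is supported in the part of \(S\) covered by squares from Proposition~\ref{prop:geometry}.
\end{lemma}
\begin{proof}
Cover \(\Gamma\) by finitely many squares \(B_j\) from Proposition~\ref{prop:geometry}, with sides less than \(\epsilon\) and with one square for each point of \(Z\). Choose smooth functions \(\theta_j\geq0\), compactly supported in \(B_j\), such that \(\sum\theta_j\leq1\) with equality near \(\Gamma\).

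\emph{Step 1: extension in one square.} Let \(y=\gamma(x)\) be a boundary graph of \(S\) in \(B_j\) that has \(D\) above it. For \(z=x+\ic y\in S\cap B_j\), put \(z^*=x+\ic\gamma(x)\) and \(t=\gamma(x)-y\). Choose matching continuous branches of \(F_n\) and \(\arg\Phi\) along the graph, and define
\begin{gather*}
\Theta(z):=\arg\Phi(z^*)+\int_{\gamma(x)}^yQ_x(x,s)ds,\\
u_{n,j}(z):=F_n(z^*)\,\kappa(z)\exp\Big(n\big(Q(z)-\ell+\ic\Theta(z)-q_0t^2/2\big)\Big).
\end{gather*}
Here \(\kappa=1\) in a regular square and \(\kappa=1-t/(\gamma_+-\gamma_-)\) in a singular one. In a singular square, \(D\) may lie below \(\gamma_-\) as well, or only there. For that graph we use the same formula in coordinates rotated by \(\pi\), and we add the two terms if both are present. Since \(\kappa\) vanishes on the opposite graph, \(u_{n,j}\) equals \(F_n\Phi^n\) on \(\Gamma\) and vanishes on the rest of \(\partial S\cap B_j\). As \(V=\ell-Q\) on \(S\), each term satisfies
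\begin{equation}\label{modulus}
|u_{n,j}|e^{nV}\leq|F_n(z^*)|\,e^{-nq_0t^2/2}.
\end{equation}

On \(\Gamma\) we have \(\nabla\log|\Phi|=\nabla Q\). By the Cauchy--Riemann equations, \(\nabla\arg\Phi=(-Q_y,Q_x)\) there. Differentiating \(\Theta\), we find
\[
\Theta_y=Q_x \qandq \Theta_x=-Q_y(z^*)+\int_{\gamma(x)}^yQ_{xx}ds=-Q_y(z)+\int_{\gamma(x)}^yq\,ds .
\]
Consequently,
\[
2\dbar\big(Q+\ic\Theta-q_0t^2/2\big)=\ic\int_{\gamma(x)}^y(q-q_0)ds-q_0t\gamma'(x),
\]
and the modulus of the right-hand side is at most \(2\epsilon q_0t\). The gradient of \(F_n(z^*)\kappa(z)\) is bounded by \(C_\epsilon\), because \(|\nabla\kappa|\lesssim(\gamma_+-\gamma_-)^{-1}\lesssim|x|^{-k}\) and \(|F_n(z^*)|\lesssim|x|^k\) in a singular square. Thus, each term satisfies
\begin{equation}\label{dbarlocal}
|\dbar u_{n,j}|e^{nV}\leq\big(C_\epsilon+C\epsilon nt\big)e^{-nq_0t^2/2}.
\end{equation}

\emph{Step 2: gluing.} Put \(u_n=F_n\Phi^n\) in \(D\), \(u_n=\sum\theta_ju_{n,j}\) on \(S\), and \(u_n=0\) elsewhere. This function is continuous and has a locally bounded gradient off finitely many \(C^1\) arcs, so it is locally Lipschitz. Its \(\dbar\)-derivative vanishes off \(S\). The terms with \(\dbar\theta_j\) and the terms \(C_\epsilon\) in \eqref{dbarlocal} contribute \(O(n^{-1/2})\) to \(\int|\dbar u_n|^2e^{2nV}dA\). By the Cauchy--Schwarz inequality and \(\sum\theta_j\leq1\), the remaining terms contribute at most
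\[
C\epsilon^2n^2\sum_j\int\theta_jt^2e^{-nq_0t^2}dA\leq C\epsilon^2\sqrt n\,\Big(\sum_j\int_\Gamma\theta_j\,ds+o(1)\Big).
\]
The last sum is the length of \(\Gamma\), which proves the second estimate in \eqref{ext}.

\emph{Step 3: the norm.} Set \(u_{n,j}:=u_n\) in \(D\cap B_j\). On \(S\), convexity gives \(|u_n|^2\leq\sum\theta_j|u_{n,j}|^2\). In \(D\), we split the integral by means of the functions \(\theta_j\) and \(1-\sum\theta_j\). The last one vanishes near \(\Gamma\). By Lemma~\ref{lem:outposts} and \eqref{growth}, its contribution to \(\|u_n\|_n^2\) tends to \(\int_O|F|^2vq^{-1/2}ds\).

In a singular square, \(W\geq0\) and \(W_{yy}\geq q_0/2\) on each vertical segment off \(S\). So the integral of \(e^{-2nW}\) over such a segment is at most \(C/\sqrt n\). The same bound holds for \(e^{-nq_0t^2}\). As the width of the square is less than \(\epsilon\), it contributes at most \(C\epsilon\).

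In a regular square, let \(t=\gamma(x)-y\) take both signs. Proposition~\ref{prop:geometry}(i) and \eqref{modulus} give
\[
|u_{n,j}|^2e^{2n(V-W)}\leq\big(|F(z^*)|^2+o(1)+C|t|\big)e^{-nbt^2}, \qquad b:=(1-\epsilon)q_0 .
\]
We claim that, for continuous \(f\) with compact support in \(B_j\),
\begin{equation}\label{layer}
\sqrt{\frac{nb}\pi}\int fv\,e^{-nbt^2}dA\to\int f(z^*)v(z^*)dx .
\end{equation}
This is clear if \(v\) is continuous. In general, let \(v\leq M\) on \(B_j\) and replace \(v\) by \(\min\{e^h,M\}\), with \(h\) as in \eqref{usz}. This changes \(v\) by at most \(M|\log v-h|\). The Gaussian is a superposition of indicator functions of the strips \(\{|t|<s\}\subset\Gamma_s\). Hence, by \eqref{usz}, both sides of \eqref{layer} change arbitrarily little in the limit, and the claim follows.

By \eqref{layer}, in the limit a regular square contributes at most
\[
b^{-1/2}\int(\theta_j|F|^2v)(z^*)\,dx\leq(1+C\epsilon)\int_\Gamma\theta_j|F|^2\frac{v\,ds}{\sqrt q}.
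\]
Summing over \(j\) proves the first estimate in \eqref{ext}.
\end{proof}

\begin{lemma}
Condition \((U)\) holds.
\end{lemma}
\begin{proof}
We use H\"ormander's theorem \cite{Hormander} in the following form. If \(\psi\) is smooth on \(\C\) with Laplacian \(\nabla^2\psi>0\), then the equation \(\dbar c=f\) has a solution with
\[
\int|c|^2e^{-\psi}dA\leq4\int|f|^2\frac{e^{-\psi}}{\nabla^2\psi}\,dA,
\]
provided that the right-hand side is finite. Take \(f=\dbar u_n\) and \(\psi=-2nV_\delta+\log(1+|z|^2)\), where \(V_\delta\) is a mollification of \(V\). As \(\delta\to0\), we have \(V_\delta\to V\) uniformly. On the support of \(f\), the Laplacian \(\nabla^2\psi\) is bounded below uniformly in \(\delta\), and almost everywhere its limit exceeds \(2nq\). So, for \(\delta=\delta(n)\) small enough, dominated convergence and \eqref{ext} give a solution \(c_n\) with
\begin{equation}\label{correction}
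\int\frac{|c_n|^2e^{2nV}}{1+|z|^2}\,dA\leq\frac Cn\int|\dbar u_n|^2e^{2nV}dA\leq\frac{C\epsilon^2+o(1)}{\sqrt n}.
\end{equation}

The function \(P_n:=u_n-c_n\) is entire. Near infinity, \(u_n=O(z^n)\), while \(c_n\) is holomorphic and \(c_n=O(z^{n-1})\) by \eqref{correction}. Hence, \(P_n\in\PP_n\). Since \(c_n/\Phi^n\) is holomorphic in \(D\), it follows from \eqref{correction} that \(c_n/\Phi^n\to0\), and so \(P_n/\Phi^n\to F\), locally uniformly in \(D\). Finally, by \eqref{growth} and \((C)\), we have \((1+|z|^2)ve^{-2nW}\leq C\) for large \(n\). Therefore, \(\limsup\|c_n\|_n\leq C\epsilon\) and
\[
\limsup\|P_n\|_n\leq\big(\|F\|^2+C\epsilon\big)^{1/2}+C\epsilon .
\]
As \(\epsilon\) is arbitrary and the functions \(F\) under consideration are dense in \(H(\chi)\), the lemma follows.
\end{proof}

Conditions \((L)\) and \((U)\) are verified, and Theorem~\ref{thm:plane} follows from Theorem~\ref{thm:criterion}.

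\end{document}
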